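# The Zakharov limit of the Euler–Maxwell system: uniform Sobolev theory and the stability threshold $\varepsilon^{5/2}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Texier justified the Zakharov approximation of the two-fluid Euler–Maxwell system for very regular WKB data, perturbed by $\varepsilon^{k_0}$ in semiclassical Sobolev norms with $k_0>9/2$. He suggested that larger perturbations are unstable. We prove uniform well-posedness and convergence for all data of Zakharov size in $H^s$, $s>5/2$, on the whole existence interval of the limit. We also prove stability for every $k_0>5/2$, and instability in high Sobolev norms for every $k_0<5/2$.

## 1. Introduction

Fix $\theta,\alpha>0$ and let $0<\varepsilon\le1$. The unknown $U=(B,E,v,n,u,m)$ is defined on $\mathbb R^3$. Here $(B,E)$ is the electromagnetic field, $v,u$ are the electron and ion velocities, and $e^{\varepsilon n},e^{\varepsilon m}$ are their densities. In the scaling of [T, §3], with $\theta=\theta_e$, the equations are

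$$
\begin{aligned}
&\partial_tB+\varepsilon^{-1}\operatorname{curl}E=0,\\
&\partial_tE-\varepsilon^{-1}\operatorname{curl}B=\varepsilon^{-2}e^{\varepsilon n}v-(\varepsilon\theta)^{-1}e^{\varepsilon m}u,\\
&\partial_tv+\theta v\cdot\nabla v+\theta\varepsilon^{-1}\nabla n=-\varepsilon^{-2}E-\theta\varepsilon^{-1}v\times B,\\
&\partial_tn+\theta v\cdot\nabla n+\theta\varepsilon^{-1}\operatorname{div}v=0,\\
&\partial_tu+\varepsilon u\cdot\nabla u+\alpha^2\nabla m=(\varepsilon\theta)^{-1}E+\varepsilon\theta^{-1}u\times B,\\
&\partial_tm+\varepsilon u\cdot\nabla m+\operatorname{div}u=0.
\end{aligned}\tag{EM}
$$

A state is *admissible* if it satisfies the Gauss laws
$$\operatorname{div}B=0,\qquad \varepsilon^2\theta\operatorname{div}E=e^{\varepsilon m}-e^{\varepsilon n}.$$
These are propagated by (EM). We write $\|f\|_{H^s_\varepsilon}=\|\langle\varepsilon D\rangle^sf\|_{L^2}$.

### Previous results

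The best result known to me for this limit is Texier's theorem [T, §§2.4, 3.2]. Let $k_0>9/2$ and $s>5/2$. Take a polarized datum in $H^\sigma$ with $\sigma>s+k_0+5$, so $\sigma>12$, and let $U_a$ be the associated high-order WKB solution. Perturb the datum by $\varepsilon^{k_0}\varphi^\varepsilon$, with $\varphi^\varepsilon$ bounded in $H^s_\varepsilon$. Then, on compact subintervals of the existence interval of $U_a$, the solution exists and
$$\|U-U_a\|_{H^s_\varepsilon}\le C\varepsilon^{k_0-1}.\tag{1.1}$$
In [T, §1.5], Texier poses the case $k_0<9/2$ as an open problem and guesses that strong instabilities then appear in short time.

For semilinear Klein–Gordon–wave models, the Zakharov limit was proved by Colin, Ebrard, Gallice and Texier [CEGT], and in the energy space by Masmoudi and Nakanishi [MN]. Dumas, Lu and Texier [DLT] proved a Raman instability for Euler–Maxwell WKB solutions with nonzero group velocity. Here, as in [T], the group velocity is zero. The long-time results of [GIP, S, BC] concern a fixed electron–ion mass ratio, whereas in (EM) that ratio is $\varepsilon^2/\theta^2$.

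### New results

Put $U^\flat=(B,n,u,m)$ and
$$\|U\|_{X^s}=\|U\|_{H^s}+\varepsilon^{-1}\|U^\flat\|_{H^{s-1}}.$$
Boundedness in $X^s$ expresses the Zakharov scaling $E,v=O(1)$, $U^\flat=O(\varepsilon)$.

**Theorem 1 (uniform well-posedness).** Let $s>5/2$ and $M_0>0$. There are $T,\varepsilon_0,C>0$ such that, for $\varepsilon\le\varepsilon_0$, every admissible datum with $\|U_0\|_{X^s}\le M_0$ has a unique solution in $C([0,T];H^s)$. Any two such solutions satisfy
$$\|U(t)\|_{X^s}\le C\|U_0\|_{X^s},\qquad \|U(t)-U'(t)\|_{X^1}\le C\|U_0-U_0'\|_{X^1}.$$

To state the limit, let $\mathcal H^s$ be the space of $Y=(\mathcal E,N,w,b)$ with $\mathcal E\in H^s(\mathbb R^3;\mathbb C^3)$, with $N,w,b$ real and in $H^{s-1}$, and with $\operatorname{div}b=0$. Define
$$\mathcal Y_\varepsilon(\tau,U)=\Big(\tfrac12e^{-i\tau}(E-iv),\ \frac m\varepsilon,\ \frac u\varepsilon+\frac v\theta,\ \frac B\varepsilon-\operatorname{curl}v\Big).$$
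On admissible states its inverse $\mathcal U_\varepsilon(\tau,Y)$ is given by
$$
\begin{gathered}
E=2\operatorname{Re}(e^{i\tau}\mathcal E),\qquad v=2\operatorname{Re}(ie^{i\tau}\mathcal E),\qquad B=\varepsilon(b+\operatorname{curl}v),\\
m=\varepsilon N,\qquad u=\varepsilon(w-v/\theta),\qquad n=\varepsilon^{-1}\log\big(e^{\varepsilon^2N}-\varepsilon^2\theta\operatorname{div}E\big).
\end{gathered}\tag{1.2}
$$
The limit system is
$$
\begin{gathered}
-2i\partial_t\mathcal E+\theta^2\nabla\operatorname{div}\mathcal E-\operatorname{curl}\operatorname{curl}\mathcal E=(N+\theta^{-2})\mathcal E+i\theta\,\mathcal E\times b,\\
\partial_tN+\operatorname{div}w=0,\qquad \partial_tw+(1+\alpha^2)\nabla N+\nabla|\mathcal E|^2=0,\qquad \partial_tb=0.
\end{gathered}\tag{Z}
$$
For $b=0$ this is the vector Zakharov system. The magnetic term appears in the formal computation of [T, §3.1], but vanishes for the WKB solution built there.

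**Theorem 2 (Zakharov limit).** Let $s>5/2$. For each datum in $\mathcal H^s$, (Z) has a unique local solution, continuous in $\mathcal H^s$.

Let $Y\in L^\infty(0,T;\mathcal H^s)$ solve (Z) on any finite interval. Let $U_0^\varepsilon$ be admissible and bounded in $X^s$, with $\mathcal Y_\varepsilon(0,U_0^\varepsilon)\to Y(0)$ in $\mathcal H^1$. Write $U^\varepsilon$ for the solution of (EM), and $Y^\varepsilon(t)=\mathcal Y_\varepsilon(t/\varepsilon^2,U^\varepsilon(t))$.

* (a) For small $\varepsilon$, $U^\varepsilon$ exists on $[0,T]$ and is uniformly bounded in $X^s$. Moreover $Y^\varepsilon\to Y$ in $C([0,T];\mathcal H^r)$ for every $r<s$.
* (b) If $Y^\varepsilon(0)\to Y(0)$ in $\mathcal H^s$ and $\|(U_0^\varepsilon)^\flat\|_{H^s}\to0$, then convergence holds for $r=s$.
* (c) If $Y\in L^\infty(0,T;\mathcal H^{s+5})$, then
$$\sup_{[0,T]}\|Y^\varepsilon-Y\|_{\mathcal H^s}\le C\big(\varepsilon^2+\|U_0^\varepsilon-\mathcal U_\varepsilon(0,Y(0))\|_{X^s}\big).$$

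**Theorem 3 (stability threshold).** Let $s>5/2$, and let $U_*^\varepsilon$ be admissible solutions of (EM), bounded in $C([0,T];X^{s+1})$.

* (a) There are $c,C,\varepsilon_0>0$ with the following property. Suppose that $\varepsilon\le\varepsilon_0$, that $U_*^\varepsilon(0)+\phi$ is admissible, and that $\|\phi\|_{H^s_\varepsilon}\le c\,\varepsilon^{5/2}$. Then the solution $U$ with this datum exists on $[0,T]$, and $W=U-U_*^\varepsilon$ satisfies
$$\varepsilon\|W\|_{L^2}+\|\varepsilon\nabla W\|_{H_\varepsilon^{s-1}}+\varepsilon^{3/2}\|W\|_{L^\infty}\le C\|\phi\|_{H^s_\varepsilon}.\tag{1.3}$$
* (b) There is $c_*=c_*(\theta,\alpha)>0$ with the following property. Let $s\ge6$ and $1\le k_0<5/2$. For small $\varepsilon$ there are times $t_\varepsilon\to0$ and perturbations $\phi^\varepsilon\in C_c^\infty$, preserving admissibility, with $\|\phi^\varepsilon\|_{H^s_\varepsilon}\le\varepsilon^{k_0}$, such that the solution exists on $[0,t_\varepsilon]$ and
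$$\|\varepsilon\nabla W(t_\varepsilon)\|_{H_\varepsilon^{s-1}}\ge\varepsilon^{\frac52-c_*(\frac52-k_0)(s-6)}.$$

Theorem 2 supplies such families $U_*^\varepsilon$, in particular for Texier's data. Estimate (1.3) gives (1.1), with $U_*^\varepsilon$ in place of $U_a$, for every $k_0>5/2$. Texier's theorem with $\varphi^\varepsilon=0$ compares these two reference solutions. Hence the suggested instability does not occur for $5/2<k_0<9/2$.

Conversely, if $s>6+1/c_*$, then (1.3) fails for perturbations of size $\varepsilon^{k_0}$, for every $k_0<5/2$. If $s$ is large in terms of $k_0$, then $\|W(t_\varepsilon)\|_{H^s_\varepsilon}\to\infty$. Thus $5/2$ is the infimum of the exponents for which the estimate (1.1) holds for all $s$. I do not claim optimality for each fixed small $s$, and I do not treat the abstract class of systems in [T, §2].

**Method and credit.** The core of the paper is a linear estimate around an arbitrary exact solution (Section 3). Weighting the slow components, symmetrizing the fast interactions and removing the others by normal forms are ideas of [JMR, T]; normal forms for Klein–Gordon equations go back to [Sh]. The new ingredients are the weight in $X^s$, explicit variables with smooth symbols in which the fast resonant interaction is symmetric, and a regularized normal form that gains two derivatives uniformly in $\varepsilon$. Theorem 2(b) uses the Bona–Smith argument [BS]. Theorem 3(b) uses stretching at a hyperbolic stagnation point, a classical mechanism for ideal fluids [FV, K].

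## 2. Preliminaries

All constants are independent of $\varepsilon$ and may depend on $\theta,\alpha$ and the Sobolev indices.

For fixed $\varepsilon$, (EM) is symmetric hyperbolic. It therefore has a unique local solution in $C_tH^s$ for $s>5/2$. This solution continues, with its initial Sobolev regularity, as long as its $W^{1,\infty}$ norm stays bounded [BCD, Ch. 4].

Let $\Lambda=\langle D\rangle$, $\mathcal B^a=B^a_{2,1}(\mathbb R^3)$ and $\mathcal B=\mathcal B^{3/2}$. The space $\mathcal B$ is an algebra contained in $L^\infty\cap W^{1,3}$. Hölder's and Sobolev's inequalities, duality and the usual tame product estimate give
$$
\begin{aligned}
\|fg\|_{H^a}&\lesssim\|f\|_{\mathcal B}\|g\|_{H^a}&&(a=-1,0,1),\\
\|fg\|_{H^{a-1}}&\lesssim\|f\|_{H^{1/2}}\|g\|_{H^a}&&(a=0,1),\\
\|fg\|_{H^r}&\lesssim\|f\|_{\mathcal B}\|g\|_{H^r}+\|f\|_{H^r}\|g\|_{\mathcal B}&&(r\ge0).
\end{aligned}\tag{2.1}
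$$
We use the control norms
$$\|U\|_{\mathcal A}=\|U\|_{\mathcal B^{5/2}}+\varepsilon^{-1}\|U^\flat\|_{\mathcal B},\qquad \|U\|_{\mathcal A'}=\|U\|_{\mathcal B}+\varepsilon^{-1}\|U^\flat\|_{H^{1/2}}.$$
Splitting at frequency $K\ge1$ gives, for $s>5/2$,
$$
\begin{aligned}
\|U\|_{\mathcal A}&\lesssim K^{3/2}\|U\|_{X^1}+K^{5/2-s}\|U\|_{X^s},\\
\|U\|_{\mathcal B}&\lesssim K^{1/2}\|U\|_{X^1}+K^{3/2-s}\|U\|_{X^s}.
\end{aligned}\tag{2.2}
$$
In particular $\|U\|_{\mathcal A}\le C_s\|U\|_{X^s}$ for some $C_s\ge1$.

Let $S^r$ be the class of smooth matrix functions with $|\partial^\beta p(k)|\le C_\beta\langle k\rangle^{r-|\beta|}$. We identify $p$ with the multiplier $p(\varepsilon D)$, so that $k=\varepsilon\xi$ and $ik=\varepsilon\nabla$. Set
$$\|h\|_\flat^2=\|h\|_{L^2}^2+\varepsilon^{-2}\|h\|_{H^{-1}}^2.$$
Since $\varepsilon\langle\xi\rangle\le\langle k\rangle$, every $p\in S^{-1}$ satisfies
$$\|\varepsilon ph\|_{H^{a+1}}\lesssim\|h\|_{H^a},\qquad\|\varepsilon ph\|_\flat\lesssim\|h\|_{H^{-1}}.\tag{2.3}$$

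**Lemma 4.** Let $c$ be a scalar function.

1. If $p\in S^r$ and $p'\in S^{1-r}$ with $r\in\{0,1\}$, then $\|[p,c]p'h\|_{L^2}\lesssim\varepsilon\|c\|_{\mathcal B^{5/2}}\|h\|_{L^2}$.
2. If $p\in S^1$ is even, then $\|[p,c]h\|_{L^2}\lesssim\varepsilon^2\|c\|_{\mathcal B^{5/2}}\|h\|_{H^1}$.
3. For $r\ge1$,
$$
\begin{aligned}
\|[\Lambda^r,c]F\|_{X^0}&\lesssim\|c\|_{\mathcal B^{5/2}}\|F\|_{X^{r-1}}+\|c\|_{H^r}\|F\|_{\mathcal A'},\\
\|cF\|_{X^r}&\lesssim\|c\|_{H^r}\|F\|_{\mathcal A'}+\|c\|_{\mathcal B}\|F\|_{X^r}.
\end{aligned}
$$
For $r=1$, the second term on each right side can be omitted.

*Proof.* Up to a constant, the Fourier transform of $[p,c]h$ is
$$\int(p(\varepsilon\xi)-p(\varepsilon\eta))\,\hat c(\xi-\eta)\hat h(\eta)\,d\eta.$$
All our norms depend only, and monotonically, on the modulus of the Fourier transform. So it suffices to bound the kernels pointwise and apply (2.1).

For 1, use $|p(k)-p(k')|\langle k'\rangle^{1-r}\lesssim|k-k'|$. This follows from the mean value theorem if $r=1$ or $|k-k'|\le\langle k'\rangle/2$, and from boundedness of $p$ otherwise.

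For 2, $|\nabla p(k)|\lesssim|k|$ gives $|p(\varepsilon\xi)-p(\varepsilon\eta)|\lesssim\varepsilon^2(|\xi-\eta||\eta|+|\xi-\eta|^2)$. The two terms are estimated by $\mathcal B\cdot L^2\subset L^2$ and $H^{1/2}\cdot H^1\subset L^2$.

For 3, (2.1) gives $\|cF\|_{X^0}\lesssim\|c\|_{\mathcal B}\|F\|_{X^0}$, and $\|cF\|_{X^a}\lesssim\|c\|_{H^a}\|F\|_{\mathcal A'}$ for $a=0,1$. Combine these with
$$|\langle\xi\rangle^r-\langle\eta\rangle^r|\lesssim|\xi-\eta|\langle\eta\rangle^{r-1}+\langle\xi-\eta\rangle^r,\qquad\langle\xi\rangle^r\lesssim\langle\eta\rangle^r+\langle\xi-\eta\rangle^r,$$
and, when $r=1$, with $|\langle\xi\rangle-\langle\eta\rangle|\le|\xi-\eta|$. ∎

## 3. The linear estimate

Let $\underline U\in C([0,T];H^s)$, $s>5/2$, solve (EM), with $\|\underline U(t)\|_{\mathcal A}\le M$. Put $V=\underline v$. In this section $W=(B,E,v,n,u,m)$ is a real solution of the following linear system, which we write as $\mathcal P_{\underline U}W=f$:

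$$
\begin{aligned}
&\partial_tB+\varepsilon^{-1}\operatorname{curl}E=f_B,\\
&\partial_tE-\varepsilon^{-1}\operatorname{curl}B-\varepsilon^{-2}v+(\varepsilon\theta)^{-1}u-\varepsilon^{-1}nV=f_E,\\
&\partial_tv+\theta V\cdot\nabla v+\theta\varepsilon^{-1}\nabla n+\varepsilon^{-2}E+\theta\varepsilon^{-1}V\times B=f_v,\\
&\partial_tn+\theta V\cdot\nabla n+\theta\varepsilon^{-1}\operatorname{div}v=f_n,\\
&\partial_tu+\varepsilon\underline u\cdot\nabla u+\alpha^2\nabla m-(\varepsilon\theta)^{-1}E=f_u,\\
&\partial_tm+\varepsilon\underline u\cdot\nabla m+\operatorname{div}u=f_m.
\end{aligned}\tag{3.1}
$$

Set
$$g=n-m+\varepsilon\theta\operatorname{div}E,\qquad \mathfrak e=\|W\|_{X^0}+\|f\|_{X^0}+\varepsilon^{-1}\|g\|_{L^2}.$$

**Proposition 5.** Suppose that $W,g\in C_tL^2$, $f\in L^1_tL^2$ and $\operatorname{div}B=0$. For $\varepsilon\le\varepsilon_0(M)$,
$$\|W(t)\|_{X^0}\le C_0\big(\|W(0)\|_{X^0}+\varepsilon^{-1}\|g(t)\|_{L^2}\big)+C(M)\int_0^t\mathfrak e\,dt',$$
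where $C_0$ depends only on $\theta,\alpha$.

*Proof.* By Friedrichs' mollifier lemma at fixed $\varepsilon$, we may assume that $W$ is $H^\infty$ in $x$. We write $O_{L^2},O_{H^{-1}},O_{H^{-2}},O_\flat$ for terms bounded by $C(M)\mathfrak e$ in the indicated norm. Repeated indices $j$ are summed.

**Step 1: slow electron variables.** Define
$$\sigma=\varepsilon^{-1}n+\theta\operatorname{div}E=\varepsilon^{-1}(m+g),\qquad\omega=\varepsilon^{-1}B-\operatorname{curl}v,\qquad q=(\sigma,\omega).$$
From (3.1) and $\operatorname{div}B=0$,
$$
\begin{aligned}
\partial_t\sigma&=\varepsilon^{-1}(-\operatorname{div}u+\theta n\operatorname{div}V+f_n)+\theta\operatorname{div}f_E,\\
(\partial_t+\theta V\cdot\nabla)\omega&=\theta\nabla V_j\times\partial_jv+\theta\varepsilon^{-1}(B\cdot\nabla V-B\operatorname{div}V)+\varepsilon^{-1}f_B-\operatorname{curl}f_v.
\end{aligned}
$$
By (2.1), the first right side is $O_{H^{-2}}$ and the second is $O_{H^{-1}}$. Since $V\cdot\nabla\omega=\partial_j(V_j\omega)-\omega\operatorname{div}V$, we get
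$$\|q\|_{H^{-1}}\lesssim\|W\|_{X^0},\qquad\partial_tq=O_{H^{-2}}.\tag{3.2}$$
For $h=\Lambda^{-2}\omega$, integration by parts and (2.1) give
$$|\langle V\cdot\nabla\omega,\omega\rangle_{H^{-1}}|=|\langle h,V\cdot\nabla h+h\operatorname{div}V\rangle_{H^1}|\le C(M)\|h\|_{H^1}^2.$$
Hence
$$\frac d{dt}\|\omega\|_{H^{-1}}\le C(M)\mathfrak e.\tag{3.3}$$

**Step 2: the fast variable.** Let $\lambda=(1+|k|^2)^{1/2}$, $\mu=(1+\theta^2|k|^2)^{1/2}$, $\Pi=kk^T/|k|^2$ and $\Pi'=I-\Pi$. Define
$$
\begin{aligned}
\mathsf A&=\lambda^2\Pi'+\Pi=\lambda^2I-kk^T,&\mathsf C&=\Pi'+\mu^2\Pi=I+\theta^2kk^T,\\
\Omega&=\lambda\Pi'+\mu\Pi,&\mathsf R&=\lambda^{-1/2}\Pi'+\mu^{1/2}\Pi.
\end{aligned}
$$
These matrices are real and even. They and their inverses are smooth at $k=0$, because their two eigenvalues are smooth functions of $|k|^2$ that agree there. They satisfy $\mathsf R\mathsf A=\Omega\mathsf R^{-1}$ and $\mathsf R^{-1}\mathsf C=\Omega\mathsf R$. Put
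$$\tilde E=\mathsf C^{-1}(E+i\theta kn),\qquad\tilde v=\mathsf A^{-1}(v+ik\times B),\qquad\zeta=\lambda^{1/2}(\mathsf R\tilde E-i\mathsf R^{-1}\tilde v).$$
Treating the ranges of $\Pi$ and $\Pi'$ separately shows that $\zeta=\mathsf TW_e$, where $W_e=(B,E,v,n)$ and $\mathsf T\in S^0$.

The functions $\tilde E,\tilde v$ are real, and the inverse formulas are
$$
\begin{aligned}
\tilde E&=\lambda^{-1/2}\mathsf R^{-1}\operatorname{Re}\zeta,&\tilde v&=-\lambda^{-1/2}\mathsf R\operatorname{Im}\zeta,\\
E&=\tilde E-i\varepsilon\theta\mu^{-2}k\sigma,&v&=\tilde v-i\varepsilon\lambda^{-2}k\times\omega,\\
n&=\varepsilon\mu^{-2}\sigma-i\theta k\cdot\tilde E,&B&=\varepsilon\lambda^{-2}\omega+ik\times\tilde v.
\end{aligned}\tag{3.4}
$$
Here $k\cdot\tilde E=(\lambda\mu)^{-1/2}k\cdot\operatorname{Re}\zeta$ and $k\times\tilde v=-\lambda^{-1}k\times\operatorname{Im}\zeta$. So (2.3) gives
$$\|(E,v)\|_{L^2}+\|(B,n)\|_\flat\lesssim\|\zeta\|_{L^2}+\|q\|_{H^{-1}}.\tag{3.5}$$

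**Step 3: the equation for $\zeta$.** The first four equations of (3.1) have the form
$$\partial_tW_e=\varepsilon^{-2}\mathsf LW_e+\varepsilon^{-1}V_j\mathsf L_jW_e-(\varepsilon\theta)^{-1}(0,u,0,0)+f_e,\qquad \mathsf L,\mathsf L_j\in S^1.$$
By Lemma 4(1), $\varepsilon^{-1}[\mathsf T,V_j]\mathsf L_jW_e=O_{L^2}$. It remains to compute the symbols $\mathsf T\mathsf L$ and $\mathsf T\mathsf L_j$. For this algebraic computation, take $V$ constant and omit $u$ and $f$.

Then $\partial_t\sigma=0$, so $\partial_t\tilde E=\partial_tE$. Using (3.4) for $n$,
$$\partial_t\tilde E=\varepsilon^{-2}\mathsf A\tilde v-i\theta\varepsilon^{-1}V(k\cdot\tilde E)+\mu^{-2}\sigma V.\tag{3.6}$$
Using (3.4) for $v$, we also have
$$i(V\cdot k)v+V\times B=ik(V\cdot v)+\varepsilon V\times\omega=ik(V\cdot\tilde v)+\varepsilon\lambda^{-2}\mathsf A(V\times\omega).$$
Therefore
$$\partial_t\tilde v=-\varepsilon^{-2}\mathsf C\tilde E-i\theta\varepsilon^{-1}k(V\cdot\tilde v)-\theta\lambda^{-2}V\times\omega.\tag{3.7}$$

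Let $(e_j)$ be the standard basis, and set
$$\mathsf K_j=\mathsf Re_jk^T\mathsf R^{-1}=k_j\Pi+(\lambda\mu)^{-1/2}(\Pi'e_j)k^T.$$
Its symmetric and antisymmetric parts are
$$\mathsf H_j=\tfrac12(\mathsf K_j+\mathsf K_j^T)\in S^1,\qquad\mathsf J_j=\tfrac12(\lambda\mu)^{-1/2}(e_jk^T-ke_j^T)\in S^0.$$
Both are $O(|k|)$. Since $\mathsf J_j$ exchanges the ranges of $\Pi$ and $\Pi'$,
$$\Omega\mathsf J_j+\mathsf J_j\Omega=(\lambda+\mu)\mathsf J_j.\tag{3.8}$$

The middle terms of (3.6) and (3.7) contribute
$$-i\theta\varepsilon^{-1}V_j(\mathsf K_j\operatorname{Re}\zeta+i\mathsf K_j^T\operatorname{Im}\zeta)$$
to $\partial_t\zeta$. Return now to variable $V$, and write $\mathcal D=\partial_t-i\varepsilon^{-2}\Omega$. We obtain
$$\mathcal D\zeta=-i\theta\varepsilon^{-1}V_j(\mathsf H_j\zeta+\mathsf J_j\bar\zeta)+V_j\mathsf G_jq+\varepsilon^{-1}\mathsf T_0u+O_{L^2},\tag{3.9}$$
where $\mathsf T_0=-\theta^{-1}\lambda^{1/2}\mathsf R\mathsf C^{-1}\in S^0$ and
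$$\mathsf G_jq=\lambda^{1/2}\big(\mu^{-2}\mathsf Re_j\,\sigma+i\theta\lambda^{-2}\mathsf R^{-1}(e_j\times\omega)\big),\qquad\mathsf G_j\in S^{-1}.$$
Because $\varepsilon^{-1}(|\mathsf H_j|+|\mathsf J_j|)\lesssim|\xi|$, it follows that
$$\mathcal D\zeta=O_{H^{-1}}.\tag{3.10}$$

**Step 4: the normal form.** Write $V=c^++c^-$, with $c^\pm=\frac12(V\pm i\underline E)$. By (EM),
$$
\begin{aligned}
\partial_tV+\varepsilon^{-2}\underline E&=-\theta\big(V\cdot\nabla V+\varepsilon^{-1}\nabla\underline n+\varepsilon^{-1}V\times\underline B\big),\\
\partial_t\underline E-\varepsilon^{-2}V&=\varepsilon^{-1}\operatorname{curl}\underline B+\varepsilon^{-2}(e^{\varepsilon\underline n}-1)V-(\varepsilon\theta)^{-1}e^{\varepsilon\underline m}\underline u.
\end{aligned}
$$
Both right sides are bounded by $C(M)$ in $L^3$. Hence so is $\partial_tc^\pm\mp i\varepsilon^{-2}c^\pm$. Together with $H^1\subset L^6$ and Lemma 4(2) for $\Omega$, this gives
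$$\big\|\mathcal D(c_j^\pm h)-c_j^\pm(\mathcal D\pm i\varepsilon^{-2})h\big\|_{L^2}\le C(M)\|h\|_{H^1}.\tag{3.11}$$

Let $\ell=\ell(M)\ge1$ be a constant, to be fixed in Step 6, and put
$$\mathsf D_\pm=\ell+i\varepsilon^{-2}(\Omega\mp1).$$
The eigenvalues of $\Omega\mp1$ are $\gtrsim|k|^2/\lambda$, and $|\mathsf G_j|\lesssim\lambda^{-1}$. Thus
$$|\mathsf D_\pm^{-1}\mathsf G_j|\lesssim(\ell+|\xi|^2)^{-1}.\tag{3.12}$$
Define
$$a_j^\pm=\varepsilon\theta(\pm1-\lambda-\mu)^{-1}\mathsf J_j\bar\zeta,\qquad d_j^\pm=\mathsf D_\pm^{-1}\mathsf G_jq,\qquad\Gamma_0=-i\varepsilon\Omega^{-1}\mathsf T_0u,$$
$$\Gamma=\Gamma_0+\sum_\pm c_j^\pm(a_j^\pm+d_j^\pm).$$
The multipliers defining $a_j^\pm$ and $\Gamma_0$ belong to $\varepsilon S^{-1}$. By (2.1), (2.3), (3.2) and (3.12), the $H^1$ norms of $a_j^\pm$, $d_j^\pm$ and $\Gamma$ are at most $C(M)\|W\|_{X^0}$. Moreover, with a constant independent of $M$ and $\ell$,
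$$\|\Gamma\|_{L^2}\lesssim(1+M)(\varepsilon+\ell^{-1/2})\|W\|_{X^0}.\tag{3.13}$$

We now differentiate the three correctors. Since $\partial_tu=(\varepsilon\theta)^{-1}E+O_{H^{-1}}$,
$$\mathcal D\Gamma_0=-\varepsilon^{-1}\mathsf T_0u+O_{L^2}.$$
By (3.10), $\partial_t\bar\zeta=-i\varepsilon^{-2}\Omega\bar\zeta+O_{H^{-1}}$. With (3.8) this gives
$$(\mathcal D\pm i\varepsilon^{-2})a_j^\pm=i\theta\varepsilon^{-1}\mathsf J_j\bar\zeta+O_{L^2}.$$
Finally, $\mathcal D\pm i\varepsilon^{-2}=\partial_t+\ell-\mathsf D_\pm$. So (3.2) and (3.12) give
$$(\mathcal D\pm i\varepsilon^{-2})d_j^\pm=-\mathsf G_jq+O_{L^2}.$$

Combine these identities with (3.9) and (3.11), and note that $\varepsilon^{-1}\|\mathsf H_j\Gamma\|_{L^2}\lesssim\|\Gamma\|_{H^1}$. Then $z=\zeta+\Gamma$ satisfies
$$\mathcal Dz=-i\theta\varepsilon^{-1}V_j\mathsf H_jz+O_{L^2}.$$
The operators $\Omega$ and $\mathsf H_j$ are self-adjoint, and $\varepsilon^{-1}[\mathsf H_j,V_j]$ is bounded on $L^2$ by Lemma 4(1). Hence
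$$\frac d{dt}\|z\|_{L^2}\le C(M)\mathfrak e.\tag{3.14}$$

**Step 5: the ions.** Put $y=\varepsilon\theta^{-1}\lambda^{-1/2}\mathsf R^{-1}\Omega^{-1}\operatorname{Im}\zeta$. This multiplier belongs to $\varepsilon S^{-1}$. By (2.3), (3.4) and (3.10),
$$\|y\|_\flat+\|\nabla y\|_\flat\lesssim\|\zeta\|_{L^2},\qquad\partial_ty=(\varepsilon\theta)^{-1}\tilde E+O_\flat.\tag{3.15}$$
By (3.4) and $\varepsilon\sigma=m+g$,
$$(\varepsilon\theta)^{-1}(E-\tilde E)=-\mu^{-2}\nabla(m+g)=-\mu^{-2}\nabla m+O_\flat.$$
Let $\gamma=(\alpha^2+\mu^{-2})^{1/2}\in S^0$, $\tilde u=u-y$ and $\tilde m=\gamma m$. Then
$$(\partial_t+\varepsilon\underline u\cdot\nabla)\tilde u+\gamma\nabla\tilde m=O_\flat,\qquad(\partial_t+\varepsilon\underline u\cdot\nabla)\tilde m+\gamma\operatorname{div}\tilde u=O_\flat.$$
Here we used Lemma 4(1) in the form $\|[\gamma,\underline u]\cdot\varepsilon\nabla m\|_{L^2}\le C(M)\varepsilon\|m\|_{L^2}$.

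The terms containing $\gamma$ cancel in the $\flat$ energy. In its $L^2$ part, integrate the transport terms by parts. In its $H^{-1}$ part, use $\varepsilon^{-1}\|\varepsilon\underline u\cdot\nabla h\|_{H^{-1}}\le C(M)\|h\|_{L^2}$. We obtain
$$\frac d{dt}\|(\tilde u,\tilde m)\|_\flat\le C(M)\mathfrak e.\tag{3.16}$$

**Step 6: conclusion.** Let $\mathcal N=\|\zeta\|_{L^2}+\|\omega\|_{H^{-1}}+\|(\tilde u,\tilde m)\|_\flat$. By (3.5), (3.15), $\gamma\ge\alpha$ and $\varepsilon\sigma=m+g$,
$$\mathcal N\lesssim\|W\|_{X^0}\lesssim\mathcal N+\varepsilon^{-1}\|g\|_{L^2},$$
with constants independent of $M$. Choose $\ell$ large and $\varepsilon_0$ small in terms of $M$. By (3.13), the same inequalities then hold with $z$ in place of $\zeta$. Integrating (3.3), (3.14) and (3.16) proves the proposition. ∎

## 4. Nonlinear stability

System (EM) reads $\mathcal P_UU=\mathcal R(U)$. With $\Phi(x)=\varepsilon^{-2}(e^{\varepsilon x}-1-\varepsilon x)$, the only nonzero components of $\mathcal R$ are
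$$\mathcal R_E=\Phi(n)v-(\varepsilon\theta)^{-1}(e^{\varepsilon m}-1)u,\qquad\mathcal R_u=\varepsilon\theta^{-1}u\times B.$$

**Proposition 6.** Let $s>5/2$, and let $U,U'\in C([0,T];H^s)$ be admissible, with $\|U\|_{\mathcal A}\le M$ and $\|U'\|_{X^s}\le M$. Suppose that $U$ solves (EM). Put $\rho=\mathcal P_{U'}U'-\mathcal R(U')$ and $W=U-U'$. For $\varepsilon\le\varepsilon_0(M,s)$, whenever the right sides are finite,
$$\|W(t)\|_{X^1}\le e^{Ct}\Big(C_0\|W(0)\|_{X^1}+C\int_0^t\|\rho\|_{X^1}\Big),\tag{4.1}$$
$$\|W(t)\|_{X^s}\le e^{Ct}\Big(C_0\|W(0)\|_{X^s}+C\int_0^t\big(\|\rho\|_{X^s}+\|W\|_{\mathcal B}\|U'\|_{X^{s+1}}\big)\Big).\tag{4.2}$$
Here $C=C(M,s)$, and $C_0\ge1$ depends only on $\theta,\alpha$. In particular, taking $U'=0$,
$$\|U(t)\|_{X^s}\le C_0e^{Ct}\|U(0)\|_{X^s}.\tag{4.3}$$

*Proof.* By (3.1), $\mathcal P_U=\mathcal P_0+\mathcal Q(U)$ with $\mathcal Q(U)=\sum_ac_aQ_a$. The $c_a$ are the six components of $(v,u)$. The $Q_a$ have constant coefficients and are uniformly bounded as maps $X^r\to X^{r-1}$ and $\mathcal A\to\mathcal A'$. Indeed, their only singular entries send $\varepsilon^{-1}n$ and $\varepsilon^{-1}B$ to the $E$ and $v$ components.

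For $r\in\{1,s\}$, we have $\mathcal P_U\Lambda^rW=f$, where
$$f=[\mathcal Q(U),\Lambda^r]W+\Lambda^r\big(-\mathcal Q(W)U'+\mathcal R(U)-\mathcal R(U')-\rho\big).$$
Since $\|U\|_{H^s}\le M+\|W\|_{H^s}$ and $\|W\|_{\mathcal A}\lesssim\min(M,\|W\|_{X^s})$,
$$(\|U\|_{H^s}+\|U'\|_{H^s})\|W\|_{\mathcal A}\le C\|W\|_{X^s}.\tag{4.4}$$
Expanding the exponentials and using (2.1) and (4.4), we get $\|\mathcal R(U)-\mathcal R(U')\|_{X^r}\le C\|W\|_{X^r}$. The factor $\varepsilon$ in $\mathcal R_u$ compensates the weight in $X^r$. Lemma 4(3) and (4.4) now give
$$\|f\|_{X^0}\le C\big(\|W\|_{X^r}+\|\rho\|_{X^r}+\mathbf 1_{r=s}\|W\|_{\mathcal B}\|U'\|_{X^{s+1}}\big).$$

By admissibility, the function $g$ associated with $\Lambda^rW$ is
$$g=\varepsilon\Lambda^r\big(\Phi(m)-\Phi(m')-\Phi(n)+\Phi(n')\big).$$
The function $\Phi$ vanishes to second order at $0$. Also $n,n',m,m'$ are $O(\varepsilon M)$ in $\mathcal B$, and $\|W^\flat\|_{\mathcal B}\le\varepsilon\|W\|_{\mathcal A}$. Thus (2.1) and (4.4) give $\|g\|_{L^2}\le C\varepsilon^2\|W\|_{X^r}$.

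Apply Proposition 5, absorb the term $\varepsilon^{-1}\|g(t)\|_{L^2}$ for small $\varepsilon$, and use Gronwall's lemma. ∎

**Proof of Theorem 1.** Take $M=4C_0C_sM_0$, and choose $T$ with $e^{CT}\le2$. As long as $t\le T$ and $\|U\|_{\mathcal A}\le M$, (4.3) gives $\|U\|_{X^s}\le2C_0\|U_0\|_{X^s}$, and hence $\|U\|_{\mathcal A}\le M/2$. By continuity and the continuation criterion, the solution exists and obeys this bound on $[0,T]$. The difference estimate is (4.1). ∎

**Proof of Theorem 3(a).** For $1\le r\le s$, we have $\|\phi\|_{X^r}\le2\varepsilon^{-r}\|\phi\|_{H^s_\varepsilon}$. As long as $\|W\|_{\mathcal A}\le1$, apply (4.1), (4.2) and Gronwall's lemma with $U'=U_*^\varepsilon$. This gives
$$\|W\|_{X^1}+\varepsilon^{s-1}\|W\|_{X^s}\le C\varepsilon^{-1}\|\phi\|_{H^s_\varepsilon}.\tag{4.5}$$
By (2.2) with $K=1/\varepsilon$,
$$\|W\|_{\mathcal A}\le C\varepsilon^{-5/2}\|\phi\|_{H^s_\varepsilon}\le Cc,\qquad\|W\|_{L^\infty}\le C\varepsilon^{-3/2}\|\phi\|_{H^s_\varepsilon}.$$
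These bounds also hold at $t=0$. Taking $Cc\le1/2$ closes the bootstrap on $[0,T]$. The first two terms in (1.3) are bounded by $C(\varepsilon\|W\|_{H^1}+\varepsilon^s\|W\|_{H^s})$, so (4.5) completes the proof. ∎

## 5. Proof of Theorem 2

### The averaged equation

The map $\mathcal Y_\varepsilon$ is linear and uniformly bounded from $X^r$ to $\mathcal H^r$. The only nonlinear component of $\mathcal U_\varepsilon$ is $n=\varepsilon\nu$, where
$$\nu=N-\theta\operatorname{div}E+\varepsilon^2\Psi_\varepsilon(\tau,Y).$$
For $r>5/2$ and small $\varepsilon$, the map $\Psi_\varepsilon:\mathcal H^r\to H^{r-1}$ and its differential are uniformly bounded on bounded sets. The linear part $\mathcal U^0_\varepsilon$ of $\mathcal U_\varepsilon$ satisfies
$$\|\mathcal U^0_\varepsilon(\tau,Y)\|_{X^r}\lesssim\|Y\|_{\mathcal H^r}+\varepsilon\|Y\|_{\mathcal H^{r+1}}.\tag{5.1}$$
By (1.2), admissible states $U,U'$ that are bounded in $X^s$ satisfy, for $1\le r\le s$,
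$$\|U-U'\|_{X^r}\le C\|\mathcal Y_\varepsilon(\tau,U-U')\|_{\mathcal H^r}+\|(U-U')^\flat\|_{H^r}+O(\varepsilon^2).\tag{5.2}$$
For $r=1$, the middle term is $O(\varepsilon)$.

Put $u_1=w-v/\theta$. On admissible states, (EM) is equivalent to
$$
\begin{aligned}
\partial_tE-\varepsilon^{-2}v&=\operatorname{curl}(b+\operatorname{curl}v)+\varepsilon^{-2}(e^{\varepsilon^2\nu}-1)v-\theta^{-1}e^{\varepsilon^2N}u_1,\\
\partial_tv+\varepsilon^{-2}E&=-\theta\big(\nabla\nu+\tfrac12\nabla|v|^2+v\times b\big),\\
\partial_tN&=-\operatorname{div}u_1-\varepsilon^2u_1\cdot\nabla N,\\
\partial_tw&=-\nabla\big(\alpha^2N+\nu+\tfrac12|v|^2\big)-v\times b\\
&\qquad+\varepsilon^2\big(\theta^{-1}u_1\times(b+\operatorname{curl}v)-u_1\cdot\nabla u_1\big),\\
\partial_tb&=\theta\operatorname{curl}(v\times b).
\end{aligned}
$$
With $\tau=t/\varepsilon^2$, we have
$$\partial_t\mathcal E=\tfrac12e^{-i\tau}\big[(\partial_tE-\varepsilon^{-2}v)-i(\partial_tv+\varepsilon^{-2}E)\big].$$
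So the system takes the form
$$\partial_tY=F(\tau,Y)+\varepsilon^2\tilde F_\varepsilon(\tau,Y),\qquad F(\tau,Y)=\sum_{|p|\le3}e^{ip\tau}F_p(Y).\tag{5.3}$$
The $F_p$ are real-polynomial maps of degree at most two, independent of $\varepsilon$. For $r>5/2$, the maps $F_p,\tilde F_\varepsilon:\mathcal H^r\to\mathcal H^{r-2}$ are uniformly bounded on bounded sets.

Terms quadratic in $(E,v)$ contain only the harmonics $0,\pm2$. Hence the $\mathcal E$ component of $F_0$ is
$$\tfrac i2\big[\operatorname{curl}\operatorname{curl}\mathcal E-\theta^2\nabla\operatorname{div}\mathcal E+(N+\theta^{-2})\mathcal E+i\theta\,\mathcal E\times b\big].$$
The means in $\tau$ of $E$, $v$ and $\frac12|v|^2$ are $0$, $0$ and $|\mathcal E|^2$. Thus $\partial_tY=F_0(Y)$ is exactly (Z). We use the periodic corrector
$$G(\tau,Y)=\int_0^\tau\big(F(\tau',Y)-F_0(Y)\big)\,d\tau'.$$

### Part (a)

Let $P_K$ be the Fourier projection on $|\xi|\le K$. Put $Y_K=P_KY$ and
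$$\eta_K=\|P_KF_0(Y)-F_0(Y_K)\|_{L^\infty\mathcal H^1}+\|Y-Y_K\|_{L^\infty\mathcal H^1}.$$
The linear part of $F_0$ commutes with $P_K$. Its quadratic part is continuous from $\mathcal H^r$ to $\mathcal H^{r-1}$ for $5/2<r<s$. Therefore $\eta_K\to0$ as $K\to\infty$.

Define
$$Y'=Y_K+\varepsilon^2G(t/\varepsilon^2,Y_K),\qquad U'=\mathcal U_\varepsilon(t/\varepsilon^2,Y').\tag{5.4}$$
The residual of $Y'$ in (5.3) is
$$\big[P_KF_0(Y)-F_0(Y_K)\big]+\big[F(\tau,Y_K)-F(\tau,Y')\big]+\varepsilon^2\big[D_YG\,\partial_tY_K-\tilde F_\varepsilon(\tau,Y')\big].\tag{5.5}$$
For fixed $K$, the last two terms are $O_K(\varepsilon^2)$ in every $\mathcal H^r$.

The state $U'$ is admissible. Its residual $\rho$ in (EM) is $D_Y\mathcal U_\varepsilon$ applied to (5.5). By (5.1) and (5.2), for $\varepsilon\le\varepsilon(K)$,
$$\|U'\|_{X^s}+\|U_0^\varepsilon\|_{X^s}\le M_1,\qquad\|\rho\|_{X^1}+\|U_0^\varepsilon-U'(0)\|_{X^1}\le C\eta_K+o(1).$$
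Here $M_1$ and $C$ are independent of $K$, and $o(1)$ refers to $\varepsilon\to0$ at fixed $K$.

Set $M=C_sM_1+2$. As long as $\|U^\varepsilon\|_{\mathcal A}\le M$, estimates (4.3) and (4.1) give
$$\|U^\varepsilon\|_{X^s}\le C,\qquad\|U^\varepsilon-U'\|_{X^1}\le C\eta_K+o(1).$$
For $K$ large and then $\varepsilon$ small, (2.2) gives $\|U^\varepsilon-U'\|_{\mathcal A}\le1$. Hence $\|U^\varepsilon\|_{\mathcal A}\le M-1$, and the bootstrap closes on $[0,T]$.

It follows that $\limsup_{\varepsilon\to0}\|Y^\varepsilon-Y\|_{L^\infty\mathcal H^1}\le C\eta_K$. Let $K\to\infty$ and interpolate.

### Part (b)

Let $U_K^\varepsilon$ be the exact solution with datum $U'(0)=\mathcal U_\varepsilon(0,P_KY(0))$. The preceding bootstrap applies to it too. For $K$ large and $\varepsilon\le\varepsilon(K)$, estimate (4.3) at the levels $s$ and $s+1$ gives, on $[0,T]$,
$$\|U_K^\varepsilon\|_{X^s}\le C,\qquad\|U_K^\varepsilon\|_{X^{s+1}}\le CK.$$

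Put $W=U^\varepsilon-U_K^\varepsilon$. By (5.2) and the hypotheses of (b),
$$\limsup_{\varepsilon\to0}\|W(0)\|_{X^r}\le C\|(1-P_K)Y(0)\|_{\mathcal H^r}\qquad(r=1,s).$$
So (4.1) gives $\|W\|_{X^1}\le CK^{1-s}$ for $\varepsilon\le\varepsilon(K)$. By (2.2), $\|W\|_{\mathcal B}\le CK^{3/2-s}$. Now (4.2) yields
$$\limsup_{\varepsilon\to0}\|W\|_{L^\infty X^s}\le\eta_K':=C\big(\|(1-P_K)Y(0)\|_{\mathcal H^s}+K^{5/2-s}\big).$$
Consequently
$$\limsup_{\varepsilon\to0}\|(1-P_{K^2})Y^\varepsilon\|_{L^\infty\mathcal H^s}\le C(\eta_K'+K^{-1}).$$
The same bound holds for $Y$ by weak lower semicontinuity, and it tends to $0$ as $K\to\infty$. The low frequencies converge by (a). This proves (b).

### Part (c)

Use (5.4) with $Y$ in place of $Y_K$. Then $Y'$ is bounded in $\mathcal H^{s+3}$, and (5.5) is $O(\varepsilon^2)$ in $\mathcal H^{s+1}$. By (5.1), $U'$ is bounded in $X^{s+1}$ and $\|\rho\|_{X^s}\le C\varepsilon^2$.

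By (a), $U^\varepsilon$ is bounded in $\mathcal A$. Estimate (4.2) and Gronwall's lemma give
$$\|U^\varepsilon-U'\|_{X^s}\le C\big(\varepsilon^2+\|U_0^\varepsilon-\mathcal U_\varepsilon(0,Y(0))\|_{X^s}\big).$$
Apply $\mathcal Y_\varepsilon$, and use $\|Y'-Y\|_{\mathcal H^s}\le C\varepsilon^2$.

### The Cauchy problem for (Z)

Given $Y_0\in\mathcal H^s$, take $U_0^\varepsilon=\mathcal U_\varepsilon(0,P_{\varepsilon^{-1/2}}Y_0)$. By (1.2) and (2.1), these data are bounded in $X^s$, and $\|(U_0^\varepsilon)^\flat\|_{H^s}\lesssim\varepsilon^{1/2}$.

By Theorem 1 and (5.3), $Y^\varepsilon$ is bounded in $L^\infty\mathcal H^s\cap W^{1,\infty}\mathcal H^{s-2}$ on a fixed interval. By Arzelà–Ascoli, a subsequence converges in $C_t\mathcal H^r_{\rm loc}$ for every $r<s$. The terms with $p\ne0$ in (5.3) then tend to $0$ in distributions. The limit thus solves (Z) in $L^\infty\mathcal H^s$, with datum $Y_0$.

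Part (a) shows that any such solution is the limit of this same family, which gives uniqueness. Part (b) gives continuity in $\mathcal H^s$. ∎

## 6. Proof of Theorem 3(b)

In Steps 1–3 the reference solution is $0$. Put
$$\kappa=\tfrac13(\tfrac52-k_0)\in(0,\tfrac12],\qquad L=\varepsilon^{-\kappa},\qquad\delta=\varepsilon^{2-\kappa}.$$
Then $\varepsilon L\le L^{-1}$ and $\delta L\le L^{-1}$.

Write $U(t,x)=\varepsilon^{-1}\mathbf U(\tau,y)$, with $\tau=t/\varepsilon^2$ and $y=x/\varepsilon$. Then $\|U\|_{H^s_\varepsilon}=\varepsilon^{1/2}\|\mathbf U\|_{H^s}$. We keep the same letters for the components of $\mathbf U$. They solve
$$
\begin{aligned}
&\partial_\tau B+\operatorname{curl}E=0,\qquad \partial_\tau E-\operatorname{curl}B=e^nv-\varepsilon\theta^{-1}e^mu,\\
&(\partial_\tau+\theta v\cdot\nabla)v+\theta\nabla n=-E-\theta v\times B,\\
&(\partial_\tau+\theta v\cdot\nabla)n+\theta\operatorname{div}v=0,\\
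&(\partial_\tau+\varepsilon u\cdot\nabla)u+\varepsilon\alpha^2\nabla m=\varepsilon\theta^{-1}(E+\varepsilon u\times B),\\
&(\partial_\tau+\varepsilon u\cdot\nabla)m+\varepsilon\operatorname{div}u=0.
\end{aligned}\tag{6.1}
$$

**Step 1: an almost steady electron vortex.** Let $(r,\vartheta)$ be polar coordinates in the $(y_1,y_2)$ plane, and let $\psi=4J_2(r)\sin2\vartheta$, where $J_2$ is the Bessel function. Then $\Delta\psi=-\psi$ and $\partial_1\partial_2\psi(0)=1$. The function $\psi$ is odd in $y_1$ and in $y_2$. It and all its derivatives are $O(\langle r\rangle^{-1/2})$.

Let $\chi$ be smooth and radial on $\mathbb R^3$, equal to $1$ on $|y|\le1$ and supported in $|y|\le2$. Put $\chi_L=\chi(\cdot/L)$ and
$$B_0=\operatorname{curl}\operatorname{curl}(\chi_L\psi e_3),\qquad v_0=-\operatorname{curl}B_0,\qquad p=\tfrac12|\nabla\psi|^2+\psi^2.$$
On $|y|<L$ we have $B_0=\psi e_3$, $v_0=(-\partial_2\psi,\partial_1\psi,0)$ and $B_0-\operatorname{curl}v_0=2\psi e_3$. There,
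$$v_0\cdot\nabla v_0+v_0\times B_0=\tfrac12\nabla|v_0|^2+2\psi\,v_0\times e_3=\nabla p.$$

Globally, the left side equals $\nabla(\chi_L^2p)+r_L$. Each term of $r_L$ is quadratic in $\psi$ and its derivatives, and contains a derivative of $\chi_L$. Thus $|\partial^\beta r_L|\lesssim L^{-1}\langle r\rangle^{-1}\mathbf 1_{|y|\le2L}$. Integration gives
$$\|r_L\|_{H^3}\lesssim L^{-1/2}(\log L)^{1/2}\lesssim L^{-1/3},\qquad\|\nabla(\chi_L^2p)\|_{H^3}+\|(B_0,v_0)\|_{H^s}\lesssim L.$$

Set
$$\mathbf U_a=\big(\delta B_0,\,-\theta\delta^2\nabla(\chi_L^2p),\,\delta v_0,\,0,0,0\big).$$
Its only residuals in (6.1) are $\theta\delta^2r_L$ in the $v$ equation and $\varepsilon\delta^2\nabla(\chi_L^2p)$ in the $u$ equation. Both are $O(\delta^2L^{-1/3})$ in $H^3$. Also $\|\mathbf U_a\|_{W^{4,\infty}}\lesssim\delta$.

**Step 2: the exact solution.** Let $j$ be the largest odd integer smaller than $s-5/2$. Then $j\ge3$ and $j\ge s-9/2$. Put $B_1=\operatorname{curl}(\chi\,y_1^jy_2e_3)$; its first component is $y_1^j$ near $0$. Let $\mathbf U$ solve (6.1) with the admissible datum
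$$\mathbf U(0)=\big(\delta B_0+\delta L^{-1}B_1,\,0,\,\delta v_0,\,0,0,0\big).$$
In the original variables, the $H^s_\varepsilon$ norm of this datum is $O(\varepsilon^{1/2}\delta L)=O(\varepsilon^{k_0+\kappa})$. It is therefore at most $\varepsilon^{k_0}$ for small $\varepsilon$.

Let $\mathbf W=\mathbf U-\mathbf U_a$. Then $\|\mathbf W(0)\|_{H^3}\lesssim\delta L^{-1}$. Give the component $m$ the weight $\alpha^2$ in the energy. The linear part of (6.1) is then skew-adjoint. The other terms are transport terms or semilinear terms of degree at least two, with uniformly bounded coefficients. As long as $\|\mathbf W\|_{H^3}\le\delta$, the usual energy estimate therefore gives
$$\frac d{d\tau}\|\mathbf W\|_{H^3}\le C_1\delta\|\mathbf W\|_{H^3}+C\delta^2L^{-1/3},\qquad C_1=C_1(\theta,\alpha).$$
Hence, for small $\varepsilon$, the solution is smooth up to
$$\tau_*=\frac{\log L}{6C_1\delta},$$
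and $\|\mathbf W\|_{H^3}\lesssim\delta L^{-1/6}$ on $[0,\tau_*]$. In particular,
$$\partial_1v_1(\tau,0)\le-\delta/2,\qquad|n|\le1\qquad(0\le\tau\le\tau_*).\tag{6.2}$$
The original time $t_\varepsilon=\varepsilon^2\tau_*$ is $O(\varepsilon^\kappa|\log\varepsilon|)$.

**Step 3: growth on an invariant axis.** The datum is equivariant under the rotations by $\pi$ about the three coordinate axes. By uniqueness, so is the solution. Thus $v(\tau,0)=0$. Moreover, on the $y_1$ axis, both $v$ and $\varpi=B-\operatorname{curl}v$ are parallel to $e_1$.

From (6.1), $\partial_\tau\varpi=\theta\operatorname{curl}(v\times\varpi)$. Combined with the equation for $n$, this gives
$$(\partial_\tau+\theta v\cdot\nabla)(e^{-n}\varpi)=\theta(e^{-n}\varpi)\cdot\nabla v.$$
Let $h$ be the restriction of $e^{-n}\varpi_1$ to the axis, and let $\Xi_\tau$ be the flow of $\theta v_1$ on the axis. Then
$$h(\tau,\Xi_\tau(y_1))=\Xi_\tau'(y_1)\,h(0,y_1),\qquad h(0,y_1)=\delta L^{-1}y_1^j\ \text{ near }0.$$

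We have $\Xi_\tau(0)=0$. By (6.2),
$$0<\Xi_{\tau_*}'(0)\le e^{-\theta\delta\tau_*/2}=L^{-c_1},\qquad c_1=\frac\theta{12C_1}.$$
Hence $h(\tau_*,\cdot)$ vanishes to order $j$ at $0$, and
$$\partial_1^j\varpi_1(\tau_*,0)=e^{n(\tau_*,0)}\,j!\,\delta L^{-1}\,\Xi_{\tau_*}'(0)^{1-j}\gtrsim\varepsilon^2L^{c_1(j-1)}.$$
Since $s-1>j+3/2$, Sobolev's inequality bounds the left side by $C\|\nabla\mathbf U(\tau_*)\|_{H^{s-1}}$.

Call this solution $U_p$ in the original variables. Since $j-1\ge s-11/2$, for small $\varepsilon$ we get
$$\|\varepsilon\nabla U_p(t_\varepsilon)\|_{H_\varepsilon^{s-1}}\ge2\,\varepsilon^{\frac52-c_1\kappa(s-6)}.\tag{6.3}$$
This proves the claim for the zero reference solution, with $c_*=c_1/3$.

**Step 4: a general reference solution.** Fix $\varepsilon$, and take $\phi^\varepsilon=U_p(0,\cdot-x_0)$. This changes only $B$ and $v$ and keeps $\operatorname{div}B=0$, so it preserves admissibility.

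Consider the approximate solution $U_*^\varepsilon+U_p(t,\cdot-x_0)$ on $[0,t_\varepsilon]$. Its residual in (EM) is pointwise bounded by
$$C_\varepsilon\big(|U_*^\varepsilon|+|\nabla U_*^\varepsilon|\big)\big(|U_p|+|\nabla U_p|\big)(t,\cdot-x_0),$$
where only the second factor is translated. As $|x_0|\to\infty$, the residual tends to $0$ in $C_tL^2$ and stays bounded in $C_tH^s$. It therefore tends to $0$ in $C_tH^3$.

The $H^3$ energy estimate at fixed $\varepsilon$ now shows that, for large $|x_0|$, the exact solution $U$ exists on $[0,t_\varepsilon]$, and
$$(U-U_*^\varepsilon)(t_\varepsilon,\cdot+x_0)\to U_p(t_\varepsilon)\quad\text{in }H^3.$$
By weak lower semicontinuity and (6.3), the required lower bound holds when $|x_0|$ is large enough. ∎
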